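\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathcal X}
\newcommand{\zz}{\mathfrak z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title[Poisson spacings and cubic shears]{Poisson spacings for random polynomials and the rigidity of cubic shears}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first $N$ values modulo one of a random polynomial of any fixed degree $d\geq3$ have Poisson local statistics, in probability, as $N\to\infty$ through all integers. In particular their spacings are exponentially distributed. Three random coefficients suffice, and the convergence is uniform under addition of an arbitrary deterministic sequence. We also prove the Berry--Tabor conjecture, in probability, for the values of a positive binary form of any even degree at least four. Both results follow from a classification theorem: an ergodic point process in a strip which is invariant under cubic shears, has bounded intensity, and has no two points on a vertical line, is a Poisson process.
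\end{abstract}

\maketitle

\section{Introduction}

The values modulo one of a generic polynomial of degree at least two are expected to be spaced like independent random points. For the pair correlation this is well understood. Rudnick and Sarnak \cite{RS} proved it for $n^d\alpha$ and almost every $\alpha$. Marklof and Str\"ombergsson \cite{MS} derived the case $d=2$ from the equidistribution of Kronecker sequences on closed horocycles, and Hille \cite{H} has recently verified their criterion for every $\alpha$ of irrationality exponent less than three.

The question behind these works is the distribution of the spacings themselves, and this depends on correlations of all orders. For a fixed degree the mean values of the high correlations are dominated by rare coefficients and do not have Poisson limits \cite{Si1,RS}, although the first few do \cite{P}. Lutsko, Rome and Technau \cite{LRT} obtain the $\ell$-point correlation of $n^d\alpha$ for almost all $\alpha$ when $d>(2\ell)^{4\ell}$. Rudnick, Sarnak and Zaharescu \cite{RSZ} obtain Poisson spacings along subsequences for certain well approximable $\alpha$. Neither result determines the spacing distribution of a typical polynomial of given degree. In this paper we determine it by classifying the possible limit processes.

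For a bounded function $\Psi$ of a locally finite configuration in $\R$, continuous in the vague topology, let $\langle\Psi\rangle$ be its expectation for the Poisson process of intensity one. Given real numbers $\theta_1,\dots,\theta_N$ and $\alpha\in[0,1]^3$, put
\[
X_N=\bigl\{N(\theta_n+\alpha_1n+\alpha_2n^2+\alpha_3n^3+k)\mid 1\le n\le N,\ k\in\Z\bigr\}.
\]

\begin{theorem}\label{T1}
For every such $\Psi$ we have
\[
\int_{[0,1]^3}\Bigl|\frac1N\int_0^N\Psi(X_N-t)\,dt-\langle\Psi\rangle\Bigr|\,d\alpha\to0
\]
as $N\to\infty$, uniformly in $\theta_1,\dots,\theta_N$. For every $s>0$, the proportion of spacings of $X_N$ which exceed $s$ tends to $e^{-s}$ in the same sense.
\end{theorem}

Taking $\theta_n=\alpha_4n^4+\dots+\alpha_dn^d$, we obtain exponential spacings, in probability, for a polynomial of degree $d\geq3$ whose coefficients have any absolutely continuous distribution.

The second result concerns the conjecture of Berry and Tabor \cite{BT} that the spectrum of a generic integrable system has Poisson statistics. A positive definite binary form $F$ of degree $2k$ defines an elliptic operator on the two-torus with eigenvalues $F(v)$, $v\in\Z^2$. If $a(F)$ is the area of $\{F\le1\}$, the desymmetrized spectrum, rescaled to density one, is
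\[
X_F=\bigl\{\tfrac12a(F)F(v)^{1/k}\mid v\in(\Z^2\setminus\{0\})/\pm\bigr\}.
\]
For pair correlations of such sequences see \cite{Sa,V,EMM}. Sinai \cite{Si2} and Major \cite{Ma} proved the full Poisson law for rough random curves, which depend on infinitely many parameters.

\begin{theorem}\label{T2}
Let $k\geq2$, and let $F$ have an absolutely continuous distribution on the positive definite binary forms of degree $2k$. Then, for every $\Psi$ as above,
\[
\frac1T\int_0^T\Psi(X_F-t)\,dt\to\langle\Psi\rangle
\]
in probability as $T\to\infty$. The proportion of spacings of $X_F\cap[0,T]$ which exceed $s$ tends to $e^{-s}$ in probability.
\end{theorem}

Let $V$ be the space of real polynomials of degree at most three. It acts on the strip $[0,1]\times\R$ by the shears $(x,y)\mapsto(x,y+P(x))$. Our main result, from which the other two follow, is this.

\begin{theorem}\label{T3}
Let $\Xi$ be a point process in $[0,1]\times\R$ with intensity $\varrho(x)\,dx\,dy$, where $\varrho$ is bounded. Assume that its law is invariant and ergodic under $V$, and that almost surely no vertical line contains two points, counted with multiplicity. Then $\Xi$ is a Poisson process.
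\end{theorem}

\begin{remark}
A point $(x,y)$ determines a hyperplane $\{P(x)=y\}$ in $V$. Theorem \ref{T3} is thus a statement about stationary hyperplane processes without parallels whose normals lie on a twisted cubic. Davidson \cite{D} conjectured the analogous statement for lines in the plane, that is, for linear shears. Kallenberg \cite{K2} disproved this with a random lattice. Positive results were known under regularity assumptions on conditional intensities \cite{K1}, which are not available for the limits considered here.
\end{remark}

\begin{remark}
We do not reach degree two, so $n^2\alpha$ and binary quadratic forms are not covered. The degree is used in Lemma \ref{bilinear}. Also, convergence in Theorems \ref{T1} and \ref{T2} is in probability and has no rate. It gives almost sure convergence only along subsequences.
\end{remark}

The proof of Theorem \ref{T3} is by contradiction. In Section \ref{S3} we replace a counterexample by one which deviates as much as possible from the Poisson law. Its self-joinings near the diagonal come from a Lie group (Section \ref{S4}), and nearby orbits diverge polynomially along this group (Section \ref{S5}). The system therefore has finite slow entropy, and in Section \ref{S6} we pass to an example for which this entropy is nearly minimal. Along a suitable abelian subgroup the divergence is linear and can be removed by a linear time change (Section \ref{S7}). This forces the ergodic components of that subgroup to be built from nilmanifolds, which leads to a contradiction (Section \ref{S8}). Section \ref{S9} contains the applications.

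The use of polynomial divergence is modelled on Ratner's work \cite{Ra}, although here no homogeneous structure is given in advance. Lemma \ref{factor} is of a type going back to Davidson and Krickeberg \cite{D,Kr}. Lemma \ref{transport} uses the velocity averaging method of \cite{GLPS}, and Lemma \ref{bilinear} is a relative of the vanishing theorems for prolongations in \cite{HM}.

\section{Preliminaries on weights}\label{S2}

A \emph{system} is an ergodic measure preserving action $u$ of $V$ on a standard probability space $(Y,\mu)$. A \emph{weight} is a Borel function $f(\omega,x)$ on $Y\times[0,1]$, nonzero for only countably many $x$ for each $\omega$, such that
\[
f(u(P)\omega,x)=f(\omega,x)\qquad\text{whenever }P(x)=0.
\]
Thus $f(u(P)\omega,x)=f_x(P(x))$ for a function $f_x$ on $\R$, which depends on $\omega$ and which we call the \emph{profile} at $x$. Put
\[
\Sigma f(\omega)=\sum_xf(\omega,x),\qquad m(f)=\int\Sigma f\,d\mu,\qquad \|f\|_p=m(|f|^p)^{1/p}.
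\]
For $B\subset[0,1]$ we write $f1_B$ for the restriction to $x\in B$. We always require $m(|f|1_B)=0$ when $B$ is a Lebesgue null set. A weight is \emph{admissible} if
\[
0\le f\le1,\qquad \int f_x(y)\,dy\le1,\qquad m(f1_B)\le|B|\ \text{ for all }B.
\]
The admissible weights on a system form a closed convex subset of $L^2(m)$.

\begin{lemma}\label{factor}
For $k\le3$ and nonnegative integrable weights $f_1,\dots,f_k$,
\[
\int\sum_{x_1,\dots,x_k\ \mathrm{distinct}}\ \prod_if_i(\omega,x_i)\,d\mu=\prod_im(f_i).
\]
\end{lemma}

\begin{proof}
We may assume that the $f_i$ live over intervals with disjoint closures. By Birkhoff's theorem for the constant polynomials, the measure $\sum_x\delta_x\otimes f_{i,x}(Ry)\,dy$ converges almost surely, as $R\to\infty$, to a measure $\sigma_i\otimes dy$. A shear moves each profile by a bounded amount, so $\sigma_i$ is $V$-invariant. Hence $\sigma_i(B)=m(f_i1_B)$.

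Let $\chi$ be a smooth compactly supported probability density on $V$. The density of $(P(x_i))_i$ under $\chi$ depends continuously on the $x_i$. Therefore
\[
\int\chi(P)\prod_i\Sigma f_i(u(RP)\omega)\,dP\to\prod_im(f_i).
\]
By the ergodic theorem the limit also equals $\int\prod_i\Sigma f_i\,d\mu$.
\end{proof}

In particular,
\begin{equation}\label{cov}
\operatorname{Cov}(\Sigma f,\Sigma g)=m(fg).
\end{equation}

Let $\mathcal B$ be the weak-$*$ compact set of functions $0\le h\le1$ on $\R$ with $\int h\le1$. The pairs $(x,f_x)$ of an admissible weight form a locally finite configuration in the locally compact space $\PP=[0,1]\times(\mathcal B\setminus\{0\})$. We write $Y_f$ for the resulting factor. It is generated by the function $\Sigma f$, as one sees by applying \eqref{cov} to the difference of the two weights in the ergodic components of a relatively independent self-joining.

A \emph{copy} of $f$ is a weight, on any system, whose configuration has the same law. We call $f$ \emph{stiff} if there is $\ve>0$ such that, in every system, the copies within $L^2$-distance $\ve$ of a given copy form a compact set.

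\begin{lemma}\label{components}
Consider a $V$-invariant point process on $[0,1]\times\R$ or on $\PP$. Suppose that its intensity $m$ is locally finite and gives no mass to any single value of $x$, and that its second factorial moment measure is at most $m\times m$. Then almost surely no two points have the same $x$, and almost every ergodic component has intensity $m$.
\end{lemma}

\begin{proof}
The first claim holds because $\{x=x'\}$ is null for $m\times m$. For the second, let $\phi\ge0$ be continuous with compact support, and let $\phi_T$ be its average under the constants in $[0,T]$. Then $\phi_T=O(1/T)$, so the sum of $\phi_T$ over the process has variance at most $m(\phi_T^2)=O(1/T)$.
\end{proof}

\section{An extremal weight}\label{S3}

\begin{proposition}\label{extremal}
If Theorem \ref{T3} is false, there is a nonzero stiff admissible weight.
\end{proposition}

\begin{proof}
Let $\Xi$ be a counterexample. There is a continuous compactly supported $0\le\varphi\le1$ such that
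\[
\mathbb E\prod_{\Xi}(1-t\varphi)\ne\exp\Bigl(-t\int\varphi\varrho\Bigr)
\]
at $t=1$. Both sides are analytic in $|t-1|<1$, so they differ for arbitrarily small $t>0$. For such $t$, the values of $t\varphi$ at the points of $\Xi$ define an admissible weight.

Let $\tilde f$ denote the weight obtained by convolving the profiles of $f$ with a fixed narrow smooth probability density, and put $\Pi_f=\prod_x(1-\tilde f(\omega,x))$. For a suitable sign $\sigma$ and a small $\lambda>0$, the functional
\[
\Phi(f)=\sigma\Bigl(\int\Pi_f\,d\mu-e^{-m(f)}\Bigr)-\lambda\,m(f+f^2)
\]
has positive supremum over all admissible weights on all systems.

\emph{The supremum is attained.} Take a maximizing sequence $f_n$ whose configurations converge in law, with $m(f_n)\to m_\infty$. By Lemma \ref{factor} the intensities converge and Lemma \ref{components} applies to the limit. So each ergodic component of the limit defines an admissible weight $f$, and $m(f)\le m_\infty$ is the same for all components.

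By \eqref{cov}, the sum of those values $\tilde f_n$ which are below $\eta$ has variance at most $\eta$. Letting $n\to\infty$ and then $\eta\to0$, we find that $\int\Pi_{f_n}$ tends to $e^{m(f)-m_\infty}$ times the mean of $\Pi_f$. This factor is at most one, and $m(f^2)$ is lower semicontinuous. Hence some component is a maximizer.

\emph{Nearby maximizers have a common support of finite measure.} Let $f$ be a maximizer. The derivative of the first term of $\Phi$ in the direction of a weight $g\geq0$ is
\[
D_f(g)=\sigma\Bigl(e^{-m(f)}m(g)-\int\sum_x\tilde g(x)\prod_{x'\ne x}(1-\tilde f(x'))\,d\mu\Bigr).
\]
By \eqref{cov}, the integral differs from $m(g)\int\Pi_f$ by at most $2\|g\|_2$. Since $\Phi(f)>0$, it follows that $D_f(g)\le2\|g\|_2$. If $g$ is supported on $\{f>0\}$, maximality gives $D_f(g)\geq\lambda m(g)$. Lemma \ref{factor} also gives
\[
|D_f(g)-D_{f'}(g)|\le2m(g)\|f-f'\|_1.
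\]
Let $f_1,f_2,\dots$ be maximizers on the same system with $\|f_i-f\|_1\le\ve\le\lambda/4$, and let $W=\bigcup_i\{f_i>0\}$. For $W'\subset W$ of finite measure, the three inequalities yield $\frac\lambda2m(W')\le2m(W')^{1/2}$. Thus $m(W)\le16\lambda^{-2}$.

\emph{Compactness.} Pass to a subsequence with weak limit $\bar f$, which is admissible, and put $g_i=f_i-\bar f$. Expand $\Phi(f_i)$ about $\bar f$ to second order. The linear terms tend to zero. The product $\Pi$ is affine in each factor, so its quadratic term is the integral of $\tilde g_i(x)\tilde g_i(x')$ over $x\neq x'$ against a fixed bounded function. By Lemma \ref{factor} these products tend weakly to zero in $L^2$. They are dominated by an integrable function, because $m(W)<\infty$. So this term also tends to zero.

The remainder is at most $\|g_i\|_1^3$, again by Lemma \ref{factor}. Therefore
\[
0\le\Phi(f_i)-\Phi(\bar f)\le-\lambda\|g_i\|_2^2+32\lambda^{-2}\ve\|g_i\|_2^2+o(1).
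\]
For small $\ve$ this forces $\|g_i\|_2\to0$. Copies of $f$ are maximizers, and their supports have measure at most $16\lambda^{-2}$, so closeness in $L^2$ implies closeness in $L^1$. Hence $f$ is stiff.
\end{proof}

\section{The group of symmetries}\label{S4}

The next lemma will be used for two different groups. Let a finite dimensional real vector space $A$ act ergodically, let $F$ be a square integrable function with values in a Hilbert space, and let $\LL\subset\mathrm{GL}(A)$ be a closed subgroup with a proper left invariant metric.

A \emph{twisted copy} of $F$, on any ergodic $A$-space, is a pair $(F',L)$ with $L\in\LL$ such that the process $F'(La\cdot\omega)$, $a\in A$, has the law of $F(a\cdot\omega)$. The distance between twisted copies is the sum of the distances in $L^2$ and in $\LL$. An \emph{$L$-joining} is a self-coupling invariant under $(\omega,\omega')\mapsto(La\cdot\omega,a\cdot\omega')$.

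\begin{lemma}\label{group}
Suppose that closed balls of radius $2\ve$ in the set of twisted copies are compact, in every ergodic $A$-space. Then there is an ergodic $A$-space $\bar Y$ carrying a copy $(F,1)$ with the following properties.
\begin{enumerate}
\item[(i)] The group $\NN$ of pairs $(n,L)$, where $n$ is an automorphism of $\bar Y$, $L\in\LL$, and $n\circ La=a\circ n$ for all $a$, is locally compact.
\item[(ii)] Each ergodic $L$-joining with $\operatorname{dist}(L,1)+\|F(\omega)-F(\omega')\|_2<\ve$ is the graph of an element of $\NN$. These elements form a relatively compact neighbourhood of the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
In a space carrying $F$, let $\mathcal S$ be the set of twisted copies which can be reached from $(F,1)$ by finitely many steps of length less than $\ve$. Those reached in $j$ steps form a relatively compact set.

If an ergodic extension enlarges $\mathcal S$, pass to it, and continue by transfinite induction. This stops at a countable ordinal. Indeed, the union of all the sets $\mathcal S$ is separable, since any countable part of it occurs at one stage, and a stage containing a dense subset contains the whole union.

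Let $\bar Y$ be the factor generated by the final $\mathcal S$. No ergodic extension of $\bar Y$ enlarges $\mathcal S$. In a joining as in (ii), the sets $\mathcal S$ of the two coordinates are linked by one step, so they consist of the same functions. The two coordinates then generate the same $\sigma$-algebra, and the joining is a graph. The corresponding automorphism and its inverse take a copy reached in $j$ steps to one reached in $j+1$ steps. This gives relative compactness, and (i) follows.
\end{proof}

We use the theorem of Gleason and Yamabe \cite{MZ}: a locally compact group which is compact modulo its identity component has arbitrarily small compact normal subgroups with Lie quotient.

Let $f_0\neq0$ be a stiff admissible weight. Apply Lemma \ref{group} with $A=V$, $\LL=\{1\}$ and $F=\Sigma f_0$. The stabilizer $K_0$ of $f_0$ is compact. By (ii), applied to the relatively independent self-joining over $Y_{f_0}$,
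\begin{equation}\label{K0}
\text{every $K_0$-invariant weight is a weight on }Y_{f_0}.
\end{equation}
Choose an open subgroup $\NN_1\supset K_0$ which is compact modulo its identity component, and a small compact normal subgroup $K$ with $\NN_1/K$ Lie. Average the translates of $f_0$ against a continuous $K_0K$-bi-invariant probability density supported near $K_0$. The result is an admissible weight $f$ close to $f_0$.

Let $Y$ be the factor generated by the $\NN_1$-translates of $f$, and let $Z$ be the Lie group through which $\NN_1$ acts faithfully on $Y$. Lifting joinings to $\bar Y$, we obtain:
\begin{equation}\label{rigid}
\parbox{0.8\textwidth}{every ergodic self-joining of $Y$ in which the two copies of $f$ are sufficiently close is the graph of an element of a fixed compact subset of $Z$.}
\end{equation}
We call $(Y,f,Z)$ a \emph{rigid model} of $f_0$.

In a rigid model we replace profiles by \emph{types} $z=(x,\ \zeta\mapsto f(\zeta\omega,x))$. The functions of $\zeta$ which occur are locally equicontinuous. So the nonzero types lie in a locally compact space, again denoted $\PP$, on which $Z$ acts continuously, preserving $x$ and the intensity $m$. We identify $\omega$ with its configuration of types.

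Let $\zz$ be the Lie algebra of $Z$, and $\zz_z$ that of the stabilizer of $z$. The space $V$ is central in $\zz$, and we write $u(X)=\exp X$ for all $X\in\zz$.

By smoothing along $Z$, and then recording all translates with an exponentially decreasing weight, we construct a bounded continuous injection $\Theta$ of $Y$ into a Hilbert space with two properties. It has bounded first and second derivatives along $Z$, and bounded subsets of $Z$ act with bounded Lipschitz constants for the metric $d(\omega,\omega')=|\Theta\omega-\Theta\omega'|$. Since $Z$ acts faithfully,
\begin{equation}\label{free}
\int d(u(X)\omega,\omega)\,d\mu\asymp|X|\qquad\text{for small }X\in\zz.
\end{equation}

\subsection*{Curves}
A \emph{curve of order $e$} is a nonzero polynomial $c\in\zz[t]$ such that, for almost every type $z$, with first coordinate $x$,
\[
c^{(j)}(x)\in\zz_z\qquad(0\le j<e).
\]
The map $t\mapsto(\,\cdot-t)^3\in V$ is a curve of order three. At a generic point, the derivatives of order less than $\dim\zz$ span the same space as the coefficients of $c$. Since $Z$ acts faithfully, the orders are therefore bounded. \emph{From now on $e\geq3$ is the maximal order.}

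\begin{lemma}\label{merge}
Let $b\in\zz[t_1,t_2]$ be divisible by $(t_1-x)^{e_1}$ and by $(t_2-x)^{e_2}$ modulo $\zz_z$, for almost every $z$. If $e_1+e_2>e$, then $b=0$.
\end{lemma}

\begin{proof}
Otherwise divide $b$ by the highest possible power of $t_1-t_2$. This preserves both divisibilities. Setting $t_1=t_2$ then gives a curve of order $e_1+e_2$.
\end{proof}

Let $U$ be the span of the coefficients of all curves of order $e$. It is spanned by the coefficients of a single such curve $c_0$, of the form $\sum t^{n_i}c_i$. Conjugation preserves orders, so $Z$ normalizes $U$ and $[X,c_0]$ is zero or of order $e$ for each $X\in\zz$. Lemma \ref{merge}, applied to $[c_0(t_1),c_0(t_2)]$, shows that $U$ is abelian.

We shall enlarge $U$ so that it contains its own infinitesimal deformations. For an abelian subspace $I\subset\zz$ put $I_z=I\cap\zz_z$. The law of $I_z$ on the Grassmannians of $I$ is a countable sum of mutually singular pieces, each carried by an irreducible real algebraic set $\XX_i$ and giving no mass to its proper algebraic subsets. We define:
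\begin{itemize}
\item $\TT_z\subset\operatorname{Hom}(I_z,I/I_z)$, the tangent space at $I_z$ to the relevant $\XX_i$;
\item $I_z^0\subset I_z$, the common kernel of the elements of $\TT_z$;
\item $\LL\subset\mathrm{GL}(I)$, the group preserving every $\XX_i$.
\end{itemize}
For example, $V_z=\{P(x)=0\}$ and $V_z^0=\{P(x)=P'(x)=0\}$.

Let $R$ be a finite dimensional commutative local algebra with maximal ideal $\mathfrak m$ and residue field $\R$. An \emph{$R$-curve} in $I$ is a polynomial $c\in(I\otimes R)[t]$ such that, for almost every $z$, there is $\tilde x\in x+\mathfrak m$ with
\begin{equation}\label{Rcurve}
c^{(j)}(\tilde x)\in I_z\otimes R\qquad(0\le j<e).
\end{equation}
The \emph{leading term} of a nonzero polynomial over $R$ is its reduction modulo $\mathfrak m^{k+1}$, where $k$ is largest such that all its coefficients lie in $\mathfrak m^k$. If a derivative of the polynomial vanishes at $\tilde x$, then the same derivative of the leading term vanishes at $x$.

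Among the abelian subspaces $I\supset U$ spanned by the coefficients of an $R$-curve $c$, for some $R$, \emph{fix one of maximal dimension}.

A given subspace $I_z\ne I$ allows only finitely many $x$ in \eqref{Rcurve}, by consideration of the leading term of $c$ modulo $I_z$. Condition \eqref{Rcurve} is algebraic. Hence, outside a proper algebraic subset of $\XX_i$, we can choose $\tilde x$ locally as a smooth function of the subspace. Differentiating \eqref{Rcurve}, we find for every $\Delta\in\TT_z$ an element $\dot x\in R$ with
\begin{equation}\label{diff}
\Delta c^{(j)}(\tilde x)\equiv\dot x\,c^{(j+1)}(\tilde x)\pmod{I_z\otimes R}\qquad(0\le j<e).
\end{equation}
Thus $c^{(j)}(\tilde x)\in I_z^0\otimes R$ for $j<e-1$. Taking leading terms, we deduce that
\begin{equation}\label{span}
\parbox{0.8\textwidth}{a nonzero linear form on $I$ vanishes on $I_z^0$ only for a null set of $z$. The same holds for $V$.}
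\end{equation}

\begin{lemma}\label{bilinear}
Let $I'$ be $I$ or $V$, and let $B:I\times I'\to\zz$ be bilinear. Suppose that, for almost every $z$, we have $B(v,v')\in\zz_z$ whenever $v\in I_z^0$ or $v'\in(I')_z^0$. Then $B=0$.
\end{lemma}

\begin{proof}
Insert the curves which span $I$ and $I'$. If the result is nonzero, its leading term over the tensor product of the two algebras satisfies the hypothesis of Lemma \ref{merge} with $e_1=e-1$ and $e_2=2$. This is a contradiction.
\end{proof}

\begin{lemma}\label{closed}
Let $\psi:I\to\zz$ be linear, with image commuting with $I$. Suppose that for almost every $z$ the restriction of $\psi$ to $I_z$ agrees modulo $\zz_z$ with an element of $\TT_z$. Then $\psi I\subset I$, and $\psi$ lies in the Lie algebra of $\LL$.
\end{lemma}

\begin{proof}
If $X$ commutes with $I$, then the flow $u(tX)$ leaves $I_z$ and $I_z^0$ unchanged. Hence $[X,\psi v]\in\zz_z$ for $v\in I_z^0$. Lemma \ref{bilinear} now gives $[\psi v,\psi v']=0$ for all $v,v'$, so $I+\psi I$ is abelian.

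By \eqref{diff}, $c+\epsilon\psi c$ is a curve over $R[\epsilon]/(\epsilon^2)$, with $\tilde x-\epsilon\dot x$ in place of $\tilde x$. Maximality gives $\psi I\subset I$. The vector field defined by $\psi$ is tangent to each $\XX_i$ on a Zariski dense set, so its flow preserves $\XX_i$.
\end{proof}

\section{Divergence of nearby orbits}\label{S5}

We work in a rigid model and put $A=V\times I$, where $I$ is either zero or the space just constructed. The spaces $A_z$, $A_z^0$ and $\TT_z$ are the products of those for the two factors. Let $Q\subset A$ be the product of the unit balls. Given scales $r,\rho$ and $L\in\LL$, write, for $a=(P,S)$,
\begin{gather*}
\omega_a=u(rP+\rho LS)\omega,\qquad\omega'_a=u(rP+\rho S)\omega',\\
D^L_{r,\rho}(\omega,\omega')=\avg_{a\in Q}d(\omega_a,\omega'_a).
\end{gather*}
When $I=0$ we write simply $D_r$.

Mark each type $z$ with $I_z$ and with the index of its variety $\XX_i$. Fix a sequence of integrable test functions on $Y$ which determines weak convergence of the marked configuration, and convergence of the second moments of its counts in compact sets. We call $\omega$ \emph{$\delta$-typical} at $(r,\rho)$ if $r,\rho\geq1/\delta$ and the following holds. For every cube of side at least $\delta$ in the ball of radius $1/\delta$ in $A$, the first $1/\delta$ test functions, evaluated at $u(rP+\rho S)\omega$ and averaged over the cube, are within $\delta$ of their means.

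Consider a sequence of pairs which are $\delta_n$-typical at scales $(r_n,\rho_n)$, with $\delta_n\to0$ and $L_n\to1$. Along a subsequence, the distribution of $(a,\omega_a,\omega'_a)$ converges to $da\,\lambda_a$, where each $\lambda_a$ is an $A$-invariant self-joining of $Y$.

For any self-joining $\lambda$, let $\pi_\lambda$ be the intensity of pairs $z\in\omega$, $z'\in\omega'$ with $x=x'$. Its marginals are at most $m$. By \eqref{cov} it depends continuously on $\lambda$, and $\lambda$ is near the diagonal joining exactly when $\pi_\lambda$ is near the diagonal copy of $m$.

\begin{lemma}\label{transport}
There are measures $\pi_a^*$ on triples $(z,z',\Delta)$ with $\Delta\in\TT_z$, whose projections to $(z,z')$ we denote by $\pi_a$, such that:
\begin{enumerate}
\item[(i)] $da\,\pi_a^*$ is invariant under the flows
\[
(a,z,z',\Delta)\mapsto(a+v,\ z,\ u(\Delta v)z',\ \Delta),\qquad v\in A_z;
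\]
\item[(ii)] $\pi_a=\pi_{\lambda_a}$ if $\lambda_a$ is a graph, and $\pi_a$ tends to the diagonal as $\lambda_a$ does, uniformly in the sequence;
\item[(iii)] $\pi_a\le\pi_\lambda$ for almost every $V$-ergodic component $\lambda$ of $\lambda_a$.
\end{enumerate}
When $I=0$, this also holds on $Y_f$ for any admissible $f$, with profiles as types.
\end{lemma}

\begin{proof}
The measure $da\,\pi_{\lambda_a}$ is the limit of $da$ times the counting measure on pairs $z\in\omega_a$, $z'\in\omega'_a$ with $|x-x'|\le\theta_n$, if $\theta_n\to0$ slowly enough.

Moving $a$ along $V_z\times L_n^{-1}I_z$ leaves $z$ unchanged. Such a move by $v=(P,S)$ changes $z'$ by $\Delta_nv$, the class of $(r_nP,\rho_nS)$ modulo $A_{z'}$. These moves preserve the counting measure integrated over $a$. Restrict to pairs with the same index $i$, record $\Delta_n$, and let $da\,\pi^*_a$ be a vague limit. Both $L_n^{-1}I_z$ and $I_{z'}$ lie in $\XX_i$, so the limit $\Delta$ is tangent to it. This proves (i).

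Consider the pairs with equal indices which are lost because $|\Delta_n|\to\infty$. For each of them, a move with $|v|\to0$ displaces $z'$ by a unit vector $w$ which lies in $V$ or in $I$ and is orthogonal to $A_{z'}$. Record $w$. The limit of this part is then invariant under $z'\mapsto u(tw)z'$, with $a$ and $z$ fixed. No nonzero measure with this invariance is carried by a graph $z'=\zeta z$. Pairs with different indices do not occur on an $A$-invariant graph either. This proves the first claim in (ii), and the second follows by taking vague limits.

For (iii), let $\phi(z,z',\Delta)\geq0$ be continuous, compactly supported, and smooth along $A$. Let $G_n(a)$ be the sum of $\phi$ over all pairs, averaged over $V$-translates of unscaled size $\ell_n$, where $\ell_n\to\infty$ slowly. Then $G_n$ tends weakly to $\pi_a^*(\phi)$. Since such local averages compute the intensities of ergodic components, it suffices to show that the convergence is strong in $L^2_{\rm loc}$.

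Partition the subspaces $A_z$ into cells of diameter $\gamma$, choose $E_j$ in the $j$th cell, and split $G_n=\sum_jG_{n,j}$ accordingly. Let $m_j$ be the mass of the relevant types in cell $j$. By typicality, $G_{n,j}\ll m_j+o(1)$ in $L^2_{\rm loc}$.

Each summand has bounded derivative along its own subspace. So, for a unit vector $v\in E_j$,
\[
v\cdot\nabla G_{n,j}=O(m_j)+\operatorname{div}O(\gamma m_j)
\]
in $L^2_{\rm loc}$ as $n\to\infty$. Multiply by a cutoff and take Fourier transforms. On $|\xi|\geq1/\gamma$, the transform of $G_{n,j}$ is concentrated on the cone $|\operatorname{proj}_{E_j}\xi|\le\sqrt\gamma|\xi|$, up to an $L^2$-error $O(\sqrt\gamma\,m_j)$.

By \eqref{span}, the total mass of the cells whose cones contain a given $\xi$ tends to zero with $\gamma$, uniformly in $\xi$. The Cauchy--Schwarz inequality with weights $m_j$ now shows that the part of $G_n$ with frequencies above $1/\gamma$ is small. This gives strong convergence.
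\end{proof}

Since $Z$ acts faithfully, there is $k_0$ such that $\zz_{z_1}\cap\dots\cap\zz_{z_{k_0}}=0$ for a set of tuples of positive measure. Let $\fg$ be the finite dimensional space of polynomial maps $X:A\to\zz$ of degree less than $k_0$, with values commuting with $I$, which satisfy the following condition. For almost every $z$ and every $a$, the restriction of $dX(a)$ to $A_z$ agrees modulo $\zz_z$ with an element of $\TT_z$.

Lemma \ref{bilinear} applies to the second derivatives of $X$ which involve $I$. Together with Lemma \ref{closed}, it shows that every $X\in\fg$ has the form
\begin{equation}\label{affine}
X(P,S)=X_0(P)+\psi S,\qquad X_0\in\fg,\quad\psi\in\operatorname{Lie}\LL.
\end{equation}

\begin{proposition}\label{diverge}
Let $K\geq1$ and $\eta>0$. For all sufficiently small $\ve>0$ and all $\eta'>0$ there is $\delta>0$ with the following property. Suppose that $\omega,\omega'$ are $\delta$-typical at $(r,\rho)$, that $|L-1|\le\delta$, and that $D^L_{r,\rho}(\omega,\omega')\le\ve$. Then there is $X\in\fg$ with $|X|=O(\ve)$ such that
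\[
d\bigl(u(X(a))\omega_a,\ \omega'_a\bigr)\le\eta\ve
\]
for all $a\in KQ$ outside a set of measure $\eta'$. The implied constant depends only on the rigid model.
\end{proposition}

\begin{proof}
It suffices to consider a limit $\lambda_a$ as above. We show that $\lambda_a$ is the graph of $\exp(X(a)+o(\ve))$ for almost all $a\in KQ$.

\emph{Step 1: if $\pi_a$ is near the diagonal, then $\lambda_a$ is a graph.} By Lemma \ref{transport}(iii) and \eqref{rigid}, its ergodic components are graphs of elements near $1$. Any two of these, $\zeta$ and $\zeta'$, agree on the types charged by $\pi_a$. All powers of $\zeta^{-1}\zeta'$ fix these types, so by \eqref{rigid} they are all near $1$. A Lie group has no small subgroups, and hence $\zeta=\zeta'$.

Call this element $\zeta_a$. It commutes with $I$. Put $\tau(a)=|\log\zeta_a|$, and put $\tau(a)=\infty$ if $\lambda_a$ is not the graph of an element near $1$.

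\emph{Step 2: propagation.} Fix a probability measure $m_0$ equivalent to $m$. By Lemma \ref{transport}(i), the conditional measure of $z'$ given $z$ is constant along $a+A_z^0$. So for every $\ve_1$ there is $\ve_2$ such that, for almost all $a$:
\begin{equation}\label{prop}
\parbox{0.8\textwidth}{if $\tau\le\ve_2$ on a subset of $a+A_z^0$ of positive measure, for all $z$ outside a set of $m_0$-measure $\ve_2$, then $\tau(a)\le\ve_1$.}
\end{equation}
Let $\kappa$ be the law of a uniform vector in a small ball of $A_z^0$, with $z$ chosen according to $m_0$. Then
\[
1_{\{\tau>\ve_1\}}\le\ve_2^{-1}\,\kappa*1_{\{\tau>\ve_2\}}.
\]
By \eqref{span}, the convolution of $\dim A$ copies of $\kappa$ is absolutely continuous. By Lemma \ref{transport}(ii) and Step 1, $\tau$ is small on most of $Q$. Iterating the last inequality, we conclude that $\tau$ is small almost everywhere on $|a|\le\frac12$.

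Moreover, if $a$ is just outside a ball, then most of the spaces $a+A_z^0$ meet that ball, by \eqref{span}. So \eqref{prop} also extends a bound $\tau\le\ve_2$ on a ball of radius between $\frac12$ and $2K$ to a bound $\tau\le\ve_1$ on a ball which is larger by a definite amount.

\emph{Step 3: linearization.} Suppose that the essential supremum $\tau_0$ of $\tau$ on such a ball is small. We claim that $W=\tau_0^{-1}\log\zeta$ is uniformly within $o(1)$ of an element of $\fg$, as $\tau_0\to0$.

Lemma \ref{transport} gives $\zeta_{a+v}z=\zeta_au(\Delta v)z$ for $v\in A_z$, with $\Delta\in\TT_z$ depending on $a$ and $z$. In the manifold $Z/\operatorname{Stab}(z)$ this says that
\begin{equation}\label{lin}
W(a+v)-W(a)\equiv\tau_0^{-1}\Delta v+o(1)\pmod{\zz_z}.
\end{equation}
Choose a set of tuples $(z_1,\dots,z_{k_0})$ of positive measure on which $\bigcap\zz_{z_i}=0$ and all estimates are uniform. For $v_i\in A_{z_i}^0$, the mixed difference of $W$ in the directions $v_1,\dots,v_{k_0}$ is $o(1)$ modulo each $\zz_{z_i}$. It is therefore $o(1)$.

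Average over the tuples and over short vectors $v_i$ pointing into the ball. Locally this gives $W=\kappa'*W+o(1)$ for a fixed signed measure $\kappa'$. As before, a convolution power of $\kappa'$ is absolutely continuous. Hence $W$ is uniformly within $o(1)$ of an equicontinuous family.

Any limit $X$ satisfies $\partial_{v_1}\cdots\partial_{v_{k_0}}X=0$ for the vectors considered. By \eqref{span} it is a polynomial of degree less than $k_0$, and by \eqref{lin} it belongs to $\fg$. This proves the claim.

\emph{Step 4.} All norms on $\fg$ are equivalent. So Step 3 and \eqref{free} improve any sufficiently small bound for $\tau$ on one of our balls to $O_K(\ve)$, and to $O(\ve)$ on $|a|\le\frac12$. Alternating this with the extension in Step 2, we cover $KQ$ in boundedly many steps. A last application of Step 3 finishes the proof.
\end{proof}

\section{Slow entropy and a minimal example}\label{S6}

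For an admissible weight $f$, fix a bounded metric on $Y_f$. Let $n_f(r,\ve)$ be the least number of $D_r$-balls of radius $\ve$ which cover a set of measure $1-\ve$, and put
\[
h(f,\ve)=\limsup_{r\to\infty}\frac{\log n_f(r,\ve)}{\log r},\qquad h(f)=\sup_{\ve>0}h(f,\ve).
\]
This is the slow entropy of Katok and Thouvenot \cite{KT}. By Lusin's theorem and the ergodic theorem, a factor map is uniformly continuous for $D_r$, uniformly in large $r$, on a set of measure close to one. So slow entropy does not increase on passing to a factor.

A rigid model has finite slow entropy. To see this, apply Proposition \ref{diverge} with $I=0$ and $K=2$ to points which are typical at all large scales. A set of such points of $D_r$-diameter $\ve$ is covered by a bounded number of sets of $D_{2r}$-diameter $\ve$, one for each element of a net in $\fg$. The bound does not depend on $\ve$.

\begin{lemma}\label{gap}
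Let $f$ be admissible, let $g$ be an admissible weight on $Y_f$, and let $0<\ve<1$. Suppose that some system carries copies $f_0,f_1,\dots$ of $f$ with $\inf_{i\ne j}\|f_i-f_j\|_2>0$. Suppose also that the corresponding configurations $\gamma_i\in Y_g$ satisfy $\int d(\gamma_i,\gamma_0)\le\ve^2/100$. Then
\[
h(f)\geq h(g,\ve)+\tfrac13.
\]
\end{lemma}

\begin{proof}
Smooth the profiles so slightly that $m(\tilde f_i\tilde f_j)\le\|\tilde f\|_2^2-3b$ for all $i\ne j$, where $b>0$. For $\omega,\omega'\in Y_f$ put
\[
O_r(\omega,\omega')=\avg_{|P|\le r}\ \sum_{|x-x'|\le r^{-0.9}}\tilde f(u(P)\omega,x)\,\tilde f(u(P)\omega',x').
\]
By Lemma \ref{transport}(ii), we have $O_r\geq\|\tilde f\|_2^2-b$ for sufficiently typical points with $D_r\le2\ve'$, if $\ve'$ is small.

Now evaluate $O_r$ on the configurations of $f_i$ and $f_j$. The terms with $x=x'$ have mean $m(\tilde f_i\tilde f_j)$ and, by \eqref{cov}, variance $O(1/r)$. The other terms have mean $O(r^{-0.9})$, by Lemma \ref{factor}. Let $M=\lfloor r^{1/3}\rfloor$. With probability $1-o(1)$, no two typical configurations among those of $f_1,\dots,f_M$ lie in a common $\ve'$-ball.

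Fix a cover by $n_f(r,\ve')$ balls. By Markov's inequality, outside a set of measure $\ve$, at least $M/2$ of these configurations are typical, are covered, and satisfy $D_r(\gamma_i,\gamma_0)\le\ve/4$. They occupy $M/2$ different balls. If two points of the system occupy a common ball in this way, then their configurations $\gamma_0$ are within $D_r$-distance $\ve$, provided $\ve'$ is small. Choosing a maximal family of points which share no ball, we obtain
\[
n_g(r,\ve)\le2n_f(r,\ve')/M.\qedhere
\]
\end{proof}

\begin{proposition}\label{minimal}
If Theorem \ref{T3} is false, there is a rigid model $(Y,f,Z)$ in which $f$ is orthogonal to all $U$-invariant weights in $L^2(m)$.
\end{proposition}

\begin{proof}
Let $h_*$ be the infimum of $h$ over all nonzero admissible weights. It is finite, by Proposition \ref{extremal} and the remark before Lemma \ref{gap}. Choose $f_0\neq0$ with $h(f_0)<h_*+\frac13$.

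Take $\ve$ with $h(f_0,\ve)>h(f_0)-\frac13$. Lemma \ref{gap}, with $g=f_0$, excludes an infinite separated family of copies of $f_0$ in a small ball. So $f_0$ is stiff. Let $(Y,f,Z)$ be a rigid model of it.

The group $u(U)$ is not relatively compact in $Z$. Otherwise $L^2(\PP,m)$ would be spanned by its eigenfunctions. An eigenfunction with frequency $\xi\in U^*\setminus\{0\}$ is supported where $\xi(c_0(x))=0$, which is a null set. So $U$ would act trivially.

Let $g$ be the projection of $f$ to the $U$-invariant weights. It is admissible by the mean ergodic theorem. Since $Z$ normalizes $U$, it is $K_0$-invariant, and by \eqref{K0} it is a weight on $Y_{f_0}$. Lifts to $\NN_1$ of widely spaced elements of $u(U)$ give separated copies of $f_0$, all with the same $g$. Lemma \ref{gap} yields $h(g)\le h(f_0)-\frac13<h_*$. Hence $g=0$.
\end{proof}

\section{Matching entire orbits}\label{S7}

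Let $I$ and $\LL$ be as in Section \ref{S4}. By \eqref{affine}, the divergence of two orbits along $I$ can be absorbed into $L$ at each scale. The small errors made in doing so could accumulate, and most of this section is spent showing that for a set of pairs of positive measure they do not.

\begin{proposition}\label{forever}
For almost every $I$-ergodic component $\nu$ of $\mu$ and every $\ve>0$, there is a probability measure $\Lambda\ll\nu\times\nu$ which is a mixture of $L$-joinings of $\nu$, with $L\in\LL$ and $|L-1|\le\ve$, such that $\int d\,d\Lambda\le\ve$.
\end{proposition}

\begin{proof}
We choose small parameters in the order $\eta,\ve,\eta',\delta$, put $\rho_j=2^j/\delta$, and finally take $r$ large. We omit $r$ from the notation. Implied constants are independent of these choices. Constants called $C$ may depend on $\eta$ and $\ve$, but not on the later parameters.

Let $\Omega$ be the set of points which are $\delta$-typical at every $\rho\geq\rho_0$. By the mean ergodic theorem for $V$ and the maximal inequality for $I$, we have $\mu(\Omega)\to1$ as $r\to\infty$.

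\emph{Step 1: fits.} Let $X\in\fg$ depend only on $P$, with $|X|=O(\ve)$, and let $|L-1|\le\ve/\rho_0$. We say that $(L,X)$ \emph{fits} $(\omega,\omega')$ at scale $\rho$ if
\[
\avg_{a\in Q}d\bigl(u(X(a))\omega_a,\omega'_a\bigr)\le c_1\eta\ve,
\]
where $c_1$ is a large constant.

Suppose that $\omega$ is typical at $\rho$. By \eqref{free}, the average distance between the predictions made by $(L,X)$ and $(L',X')$ is comparable to $|X-X'|+\rho|L-L'|$, as long as this quantity is below a fixed constant, up to an error tending to zero with $\delta$. So if both fit and $\rho|L-L'|=O(\ve)$, then
\begin{equation}\label{unique}
|X-X'|+\rho|L-L'|=O(\eta\ve).
\end{equation}
If $\omega\in\Omega$ and both fit at all scales from $\rho_0$ to $\rho$, then \eqref{unique} follows by induction on the scale, without the assumption on $L-L'$.

\emph{Step 2: following a pair.} Fix a large integer $J$. A \emph{seed} at index $j\le J$ is a triple $(\omega,\omega',L)$ such that $|L-1|\le\eta\ve/\rho_0$, the pair $(L,0)$ fits at $\rho_j$, and both points are typical at $\rho_j,\dots,\rho_J$.

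Start from $(L_j,X_j)=(L,0)$. Suppose that $(L_i,X_i)$ fits at $\rho_i$ and that $|X_i|\le\ve$. Proposition \ref{diverge}, with $K=100$, gives an element $X_{i+1}(P)+\psi S$ of $\fg$, and comparison with the fit gives
\[
|X_{i+1}-X_i|+|\psi|=O(\eta\ve).
\]
Put $L_{i+1}=L_i\exp(\psi/\rho_i)$. Then $(L_{i+1},X_{i+1})$ fits at $\rho_{i+1}$, and $|L_{i+1}-L|=O(\eta\ve/\rho_j)$. The seed \emph{exits} if $|X_i|>\ve$ for some $i\le J$; this requires $i\geq j+2$. Otherwise we stop at $i=J+1$.

Let $(\rho_p,L_p,X_p)$ be the final data of a seed $p$. For $S,w\in I$ put
\[
p(S,w)=\bigl(u(L_pS)\omega,\ u(S+w)\omega'\bigr).
\]
Call $S$ \emph{good} if $(L_p,X_p+w)$ fits $p(S,w)$ at all scales from $\rho_0$ to $\rho_p$, for all $|w|\le3\ve$. By Proposition \ref{diverge} and the Hardy--Littlewood inequality, all but a proportion $C\eta'$ of the ball $|S|\le3\rho_p$ is good. The \emph{slab} of $p$ is the set of $p(S,w)$ with $|S|\le\rho_p$, $S$ good, $u(L_pS)\omega\in\Omega$ and $|w|\le\ve$. We regard it as a subset of the parameter space $I\times I$ of the orbit.

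Suppose that the slabs of $p$ and $q$ meet, with $\rho_q\le\rho_p$. Applying \eqref{unique} at a common point, we find that the starting pair of $q$ equals $p(S,w)$ with
\begin{equation}\label{meet}
\begin{gathered}
|S|\le3\rho_p,\qquad|w|\le3\ve,\\
|X_p+w-X_q|+\rho_q|L_p-L_q|=O(\eta\ve).
\end{gathered}
\end{equation}
\emph{If $q$ exits, this $S$ is not good.} Indeed $|X_p+w|\geq\ve/2$ in that case, whereas $X=0$ fits $q$ at its starting scale, so goodness would contradict \eqref{unique}.

\emph{Step 3: removing crowded points.} For $H\subset Y$ write $H^{(\rho)}=\bigcup_{|S|\le\rho}u(S)H$. Consider the points which are atypical at $\rho_j$, or at which $\Omega$ has density less than $\frac12$ in the $I$-ball of radius $\rho_j/2$. Let $E_j$ be the $3\rho_j$-neighbourhood of this set. By the maximal inequality, for a set of components $\nu$ whose probability tends to one with $r$,
\begin{equation}\label{goodnu}
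\nu(\Omega)\geq\tfrac34,\qquad\nu\Bigl(\bigcup_jE_j^{(200\rho_j)}\Bigr)\le\tfrac14.
\end{equation}
Fix such a $\nu$, let $\ell=\dim\LL$, and let $\beta>0$ be small.

Starting from $H_{J+1}=\emptyset$, define sets for decreasing $j$ as follows. Let $T_j$ consist of those $\omega\notin H_{j+1}\cup E_j$ for which
\[
\bigl\{(\omega',L)\mid\omega'\notin H_{j+1}\cup E_j,\ \ |L-1|\le\eta\ve/\rho_0,\ \ D^L_{2\rho_j}(\omega,\omega')\le\eta\ve\bigr\}
\]
has measure at least $\beta$ for $\rho_j^\ell\,d\nu\,dL$. Then put
\[
H_j=(H_{j+1}\cup E_j\cup T_j)^{(100\rho_j)}.
\]

Write $\omega\sim_j\omega'$ if $D^L_{\rho_j}(\omega,\omega')\le c_2\ve$ for some $|L-1|\le\ve/\rho_0$, or if this holds with the points interchanged. Here $c_2$ is large enough to include all the fits in Step 2. We claim that
\begin{equation}\label{sparse}
\nu\{\omega'\notin H_j\mid\omega'\sim_j\omega\}\le C\beta\qquad(\omega\notin H_j).
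\end{equation}
To see this, sort the points $\omega'$ into $C$ classes according to the approximate values of $L$ and of the polynomial given by Proposition \ref{diverge}. Two points of one class satisfy the conditions in the definition of $T_j$ for a set of $L$ of measure at least $C^{-1}\rho_j^{-\ell}$. They are not in $T_j$, so each class has measure at most $C\beta$.

Up to measure $\frac14$, the space $Y$ is covered by finitely many sets of $D^1_{\rho_0}$-diameter $\ve$. So by \eqref{sparse} we can fix $\beta$, independently of $J$, such that $\nu(H_0)\geq\frac12$. Put $T=\bigcup_jT_j^{(\rho_j/2)}$. Since $H_0\subset\bigcup_j(E_j\cup T_j)^{(200\rho_j)}$, the maximal inequality and \eqref{goodnu} give $\nu(T)\gg1$.

Assign to each $\omega\in T$ an index $j(\omega)$ witnessing its membership. Translating the triples in the definition of $T_j$, we obtain a family of seeds whose mass for $\rho_{j(\omega)}^\ell\,d\nu\,d\nu\,dL$ is at least
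\begin{equation}\label{seeds}
\beta\,\nu(T)\gg\beta.
\end{equation}

\emph{Step 4: few of these seeds exit.} Let $B$ be the set of pairs with $\omega\sim_j\omega'$, where $j\le J$ is the least index for which both points are outside $H_j$. This index is determined by one of the two points alone. So \eqref{sparse} gives $(\nu\times\nu)(B)\le C\beta$.

If one of our seeds starts at $j$ and exits at $i$, then both coordinates of its slab avoid $H_i$, because $H_{j+1}\supset H_i^{(50\rho_i)}$. Hence the slab lies in $B$. By the definition of $E_i$, it has volume at least $C^{-1}\rho_i^{\dim I}$.

On each orbit of $I\times I$, select a maximal disjoint family of exiting slabs, in order of decreasing scale. Every exiting seed $q$ is related by \eqref{meet} to a selected $p$, with $S$ not good. Moreover, the matrix $L$ of $q$ is within $O(\eta\ve/\rho_{j(\omega)})$ of $L_p$. So the seeds attached to $p$ have mass at most $C\eta'$ times the volume of the slab of $p$. Averaging over large boxes in the orbits (Calder\'on's transference \cite{C}), we find that the exiting seeds have total mass at most $C\eta'\beta$.

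For small $\eta'$, most of the mass in \eqref{seeds} therefore does not exit. The same covering argument, without the gain $\eta'$, shows that the slabs of the remaining seeds fill a set of $\nu\times\nu$-measure at least $\beta/C$.

For a constant $c$, let $W(c)$ be the set of triples with
\[
\omega\in\Omega,\qquad|L-1|\le\ve/\rho_0,\qquad D^L_\rho(\omega,\omega')\le c\ve\ \text{ for all }\rho\geq\rho_0.
\]
Letting $J\to\infty$, we have shown that $W(c_2)$ projects onto a set of pairs of positive measure.

\emph{Step 5: an invariant measure.} For fixed $c$ and small $\ve$, the pair determines $L$ in $W(c)$. Indeed, two different matrices would be told apart, as in Step 1, at the scale where $\rho|L-L'|$ is a small constant.

The $I\times I$-saturation of $W(c_2)$ therefore has countable fibres over $Y\times Y$. Equip it with $\nu\times\nu$ times counting measure. This measure is preserved by the flow
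\[
(\omega,\omega',L)\mapsto(u(LS)\omega,u(S)\omega',L).
\]
By the maximal inequality and \eqref{goodnu}, the orbit of almost every triple in $W(c_2)$ visits $W(c_3)$ with lower density at least $\frac14$, for a large constant $c_3$. The set $W(c_3)$ has finite measure. By the ergodic theorem, the saturation of $W(c_2)$ under this flow has finite measure too.

Normalize this measure and project it to $Y\times Y$. We get a mixture $\Lambda\ll\nu\times\nu$ of $L$-joinings of $\nu$ with
\[
\avg_{|P|\le r}\int d(u(P)\omega,u(P)\omega')\,d\Lambda=O(\ve).
\]
So $u(P)\nu$ has the required property, with $\sqrt\ve$ in place of $\ve$, for all but a proportion $O(\sqrt\ve)$ of the $P$. The law of $\nu$ is $V$-invariant, and the proposition follows on letting $\ve\to0$.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S8}

Suppose that the theorem is false, and take the rigid model of Proposition \ref{minimal}. For a dyadic interval $B$ put $\phi_B=\Sigma(f1_B)-m(f1_B)$, and put $\phi=\phi_{[0,1]}$. By \eqref{cov} and Proposition \ref{minimal}, these functions are orthogonal to all $U$-invariant functions.

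The part of $f$ on which $I_z=E$ is invariant under $E$, so its $I$-spectrum lies in $E^\perp$. We can therefore choose an $I$-ergodic component $\nu$ which satisfies Proposition \ref{forever} and has the following properties.
\begin{enumerate}
\item[(a)] $\phi$ is a nonzero element of $L^2(\nu)$, and $\int\Sigma(f1_B)\,d\nu\le|B|$ for all dyadic $B$.
\item[(b)] The spectral measure of $\phi$ gives no mass to $U^\perp$. It is carried by the $\LL$-invariant set $\mathcal C=\bigcup_i\bigcup_{E\in\XX_i}E^\perp$.
\item[(c)] The spectral measure of $\phi_B$ is carried by those $\xi\in I^*$ for which the polynomial $\xi(c_0(t))$ has a multiple root in $\bar B$.
\item[(d)] No line in $I$ acts trivially on $(Y,\nu)$.
\end{enumerate}
For (d), note that the subspace which acts trivially is a $V$-invariant function of the component. It is therefore constant, and so it is zero.

\emph{Step 1: Lemma \ref{group} applies to $(Y,\nu)$, $\Theta$ and $\LL$.} For a function on $I$, let $\|\cdot\|_*$ be the supremum of the averages of its norm over balls centred at $0$. By (d) there is $\ve_*>0$ such that, for generic $\omega$ and for $L$ close enough to $1$ in terms of $\omega$,
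\begin{equation}\label{freeness}
\|\Theta(u(LS)\omega)-\Theta(u(S)\omega)\|_*<\ve_*\quad\Longrightarrow\quad L=1.
\end{equation}
To see this, consider the ball of radius $|L-1|^{-1}$.

Let $(\Theta_i,L_i)$ be twisted copies within a small distance $\ve$ of $(\Theta_0,1)$, and let $g_i(S)$ be their values along a random orbit. Fix $\eta>0$. By Proposition \ref{forever} and the maximal inequality, there is a finite set of generic points $\omega^*$ such that, for each $i$, with probability at least $\frac12$,
\[
\|g_i-g_0\|_*=O(\ve)\qquad\text{and}\qquad\|g_i(S)-\Theta(u(M_iS)\omega^*)\|_*\le\eta
\]
for one of the points $\omega^*$ and some $M_i\in\LL$ near $1$.

On some generic orbit this happens for infinitely many $i$ with the same $\omega^*$. Pass to a subsequence along which $M_i$ converges. By \eqref{freeness}, $M_i=M_j$ for large $i$ and $j$, and then $\|\Theta_i-\Theta_j\|_1\le2\eta$. So a small ball contains no infinite separated sequence, as required.

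\emph{Step 2: a nilmanifold.} Let $\bar Y$ and $\NN$ be given by Lemma \ref{group}. Since $\Theta$ is injective, $\bar Y$ is an extension of $(Y,\nu)$. Lift $\Lambda$ relatively independently to $\bar Y\times\bar Y$. The lift is absolutely continuous, and most of it is carried by graphs of elements of $\NN$. So some orbit of $\NN$ has positive measure, and by ergodicity $\bar Y=\NN/\Gamma$.

The group $\Gamma$ is discrete. Indeed, suppose that an element near the identity fixes a generic point. Applying \eqref{freeness} to uniformly continuous functions on $\NN/\Gamma$, we get $L=1$. The element then fixes a dense $I$-orbit, so it is trivial.

By the theorem of Gleason and Yamabe, $\bar Y$ has a factor $G/\Gamma'$ on which $\phi$ has nonzero projection. Here $G$ is a connected Lie group, which we may take simply connected, and $\Gamma'$ is a lattice. The image of $I$ is an abelian normal subgroup which acts ergodically, and $G$ acts on it through $\LL$.

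We now use three standard facts \cite[Theorem 8.24, Corollary 3.5 and Chapter II]{Rag}.
\begin{itemize}
\item (Auslander) If $R$ is a closed connected solvable normal subgroup of a Lie group $G$ and $\Gamma'$ is discrete, then the closure of the image of $\Gamma'$ in $G/R$ has solvable identity component.
\item (Mostow) In a connected solvable Lie group, the product of a lattice with the nilradical is closed.
\item (Malcev) A lattice in a simply connected nilpotent group is cocompact and defines a rational structure on the Lie algebra. Its product with a connected rational normal subgroup is closed.
\end{itemize}
Since $u(I)\Gamma'$ is dense, the first fact shows that $G$ is solvable and the second that it is nilpotent.

Let $\mathcal Q$ be the set of $X$ in the complexified Lie algebra of $G$ with $(\operatorname{ad}X)^2=0$. It is defined over $\mathbb Q$, is invariant under conjugation, and contains the image of $I$. Its span is thus a rational ideal containing that image. By the third fact, $\mathcal Q$ spans the whole Lie algebra.

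\emph{Step 3: the spectrum.} The space $L^2(G/\Gamma')$ is a countable sum of irreducible representations. In each of them the $I$-spectrum is the invariant measure class on one $G$-orbit in $I^*$, since unipotent orbits are closed. So there is an orbit $\mathcal O$ such that the spectral measure of $\phi$ has a nonzero part which is absolutely continuous on $\mathcal O$. By (b), we have $\mathcal O\subset\mathcal C$ and $\mathcal O\not\subset U^\perp$.

Regard $\xi\circ c_0$ as a binary form. It has a multiple root for all $\xi\in\mathcal O$, and hence for all $\xi$ in the complexified orbit. On a Zariski open subset $\mathcal O'$ of that orbit, the form is nonzero and its multiple roots vary holomorphically.

An element of $\mathcal Q$ moves $\xi$ along a line, so it gives a pencil of forms $p+sq$. If $t(s)$ is a multiple root, then differentiating $p(t(s))+sq(t(s))=0$ gives $q(t(s))=0$. Hence $t(s)$ is constant. Since $\mathcal Q$ spans the Lie algebra, the multiple roots form one fixed finite set on all of $\mathcal O'$.

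Let $\Pi$ be the spectral projection to the real points of $\mathcal O'$, so that $\Pi\phi\ne0$. By (c), $\Pi\phi_B=0$ unless $\bar B$ contains one of these finitely many roots. But by (a) and domination by $\Sigma f\in L^2(\nu)$, we have $\|\phi_B\|_{L^2(\nu)}\to0$ uniformly as $|B|\to0$. Writing $\phi=\sum_B\phi_B$ over finer and finer dyadic partitions, we obtain $\Pi\phi=0$. This contradiction proves Theorem \ref{T3}. \qed

\section{Polynomials modulo one and binary forms}\label{S9}

By Lemma \ref{components} and Theorem \ref{T3}, a $V$-invariant process with bounded intensity is Poisson as soon as its second factorial moment measure is at most the square of its intensity.

\begin{proof}[Proof of Theorem \ref{T1}]
Let the $\theta_n$ depend on $N$ in any way. Choose $\alpha_0,\dots,\alpha_3$ independently and uniformly modulo one, and consider
\[
\Xi_N=\Bigl\{\Bigl(\frac nN,\ N(\theta_n+\alpha_0+\alpha_1n+\alpha_2n^2+\alpha_3n^3+k)\Bigr)\ \Big|\ 1\le n\le N,\ k\in\Z\Bigr\}.
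\]
A shear translates the coefficients, so the law of $\Xi_N$ is $V$-invariant. The values at two different $n$ are independent and uniform modulo one, and points with the same $n$ are at least $N$ apart. Every limit of $\Xi_N$ therefore has intensity $dx\,dy$ and satisfies the second moment bound. Hence $\Xi_N$ converges to the Poisson process. So does its projection, which is $X_N-t$ with $t$ uniform in $[0,N]$.

Let $\Psi_R$ be the average of $\Psi$ over translations by $[0,R]$. Replacing $\Psi$ by $\Psi_R$ does not change the inner integral in the theorem. The limit superior of the whole expression is thus at most $\langle|\Psi_R-\langle\Psi\rangle|\rangle$. This tends to zero as $R\to\infty$, because the Poisson process is ergodic.

For the spacings, let $\Psi$ count the points in $[0,1]$ which are followed by a gap longer than $s$. This function is almost surely continuous for the Poisson process, and it is uniformly integrable by the second moment bound. Its Poisson expectation is $e^{-s}$, and the same argument applies.
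\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume that $F$ has a smooth compactly supported density. Let $E=T\tau$, where $\tau$ is independent of $F$ and has a smooth density with compact support in $(0,\infty)$. Put $\lambda_v=F(v)^{1/k}$ and
\[
\Xi_T=\bigl\{(v_2/v_1,\ \lambda_v-E)\mid v\in(\Z^2\setminus\{0\})/\pm\bigr\}\subset\mathbb P^1(\R)\times\R.
\]
We study a joint limit of $(F,\tau,\Xi_T)$, conditionally on $(F,\tau)$. All moments below are computed with an arbitrary continuous function of $(F,\tau)$ inserted.

After integration over $E$, the first moment is a Riemann sum in $v/\sqrt T$. The limiting intensity is $\frac12F(1,x)^{-1/k}\,dx\,dy$, and its projection to the $y$-axis has density $\frac12a(F)$.

Now consider pairs $v\ne\pm w$. If their directions are separated by an angle at least $\ve$, then $(\lambda_v-E,\lambda_w-E)/T$ has a continuous density. The sum over such pairs is again a Riemann sum, and it converges to the product of the intensities.

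For the other pairs we choose signs so that $0<|v-w|\ll\ve\sqrt T$. The linear form $F\mapsto F(v)-F(w)$ has norm $\gg T^{k-1/2}|v-w|$. So both values lie within $O(1)$ of $E$ with probability $O(T^{-3/2}|v-w|^{-1})$. Summing over the $O(T)$ vectors $v$ and over $w$ gives $O(\ve)$. This proves the second moment bound.

For a fixed form $G$ of degree $2k$, the substitution $F\mapsto F+G/T$ changes the law of $F$ by $o(1)$ in total variation. In the limit it acts by
\[
y\mapsto y+\frac{\tau\,G(1,x)}{k\,F(1,x)}.
\]
In the coordinates $(x,F(1,x)y)$, the conditional law is therefore invariant under all polynomial shears of degree at most $2k$. Theorem \ref{T3} applies on every bounded interval of $x$, so the conditional limit is Poisson.

Project to the $y$-axis and multiply by $\frac12a(F)$. Since the limit no longer depends on $(F,\tau)$, it is unchanged if these are given any absolutely continuous joint law. Hence $X_F-t$ converges to the Poisson process of intensity one when $t$ is uniform in $[0,T]$. The argument with $\Psi_R$ in the preceding proof now gives convergence in probability. It also gives the statement on spacings, since the mean counts converge to their Poisson values.
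\end{proof}

\end{document}
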